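\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

\title{\bf On the Second Main Theorem for slowly moving abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X\to S$ be a projective family of abelian varieties, with arbitrary variation and arbitrary degenerate fibres. Let $f$ be a Zariski dense entire curve in $X$ whose projection to $S$ has small growth. We prove the Second Main Theorem with truncation $1$ for $f$ and every reduced divisor of $X$. We also prove that the contact of $f$ with every subscheme of codimension at least $2$ is negligible. Both results apply to all Zariski dense transcendental sections of abelian schemes over affine curves.
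\end{abstract}

\noindent\textbf{\textit{Keywords:}} holomorphic curve, moving target, abelian scheme, jet space.

\noindent\textbf{\textit{Mathematics Subject Classification 2020:}} 32H30, 14K12, 12H05.

\section{Introduction}

Let $X\subset\PP^N$ be a complex projective manifold. Let $Y$ be a \emph{covering} of $\C$, that is, a connected Riemann surface with a finite holomorphic map $\rho:Y\to\C$. The main case is $Y=\C$. Given a holomorphic curve $f:Y\to X$, we want to compare its growth with the number of points where it meets a subvariety.

Put $w_r(z):=\log^+\big(r/\max\{1,|z|\}\big)$. For a closed subscheme $Z$ of $X$ not containing $f(Y)$, let $\ord_yf^*Z$ be the least vanishing order at $y$ of the pull-backs of its local equations. The \emph{counting function} and its \emph{truncation at level $1$} are
\[
N_f(r,Z):=\frac1{\deg\rho}\sum_{y}w_r(\rho(y))\ord_yf^*Z,\qquad
N^{[1]}_f(r,Z):=\frac1{\deg\rho}\sum_{f(y)\in Z}w_r(\rho(y)).
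\]
We write $m_f(r,Z)$ for the proximity function and $N_{\rm ram}(r)$ for the counting function of the ramification divisor of $\rho$. The characteristic function with respect to a divisor $D$ is $T_f(r,D)$, or $T_f(r)$ when $D$ is a hyperplane section. For effective $D$, the First Main Theorem reads
\[
T_f(r,D)=m_f(r,D)+N_f(r,D)+O(1).
\]
\emph{All asymptotic estimates below hold as $r\to\infty$ outside a set of finite Lebesgue measure. This set may depend on all the data, including $\eps$.}

A conjecture of Griffiths, in the truncated form due to Vojta (see \cite{Vojta}), predicts that
\begin{equation}\label{conj}
T_f(r,K_X+D)\le N_f^{[1]}(r,D)+\eps T_f(r)
\end{equation}
for every Zariski dense $f:\C\to X$, every simple normal crossing divisor $D$ and every $\eps>0$. In its \emph{moving target} case, we are given a surjective morphism $p:X\to S$ onto a projective manifold, and we assume that
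\begin{equation}\label{slow}
T_{p\circ f}(r)+N_{\rm ram}(r)+\log r=o\big(T_f(r)\big).
\end{equation}
One then regards $f$ as a curve in a slowly moving fibre of $p$.

Yamanoi settled this case when the fibres are curves \cite{Y2}. He also proved (\ref{conj}) for a fixed abelian variety \cite{Y1}, after work of Siu--Yeung \cite{SY} and Noguchi--Winkelmann--Yamanoi \cite{NWY1}; see \cite{NWY2} for semi-abelian varieties. Moving subvarieties of a \emph{fixed} abelian or semi-abelian variety are treated in \cite{Y3,CDY}. These proofs use that the jet spaces of the group are products, which fails when the group varies. Corvaja--Noguchi--Zannier \cite{CNZ} began to extend the theory to analytic sections of abelian schemes, with results in particular for elliptic schemes and for families with good reduction at the puncture. For recent progress when $X$ is a surface, see \cite{Surf1,Surf2}. To our knowledge, the moving target case of (\ref{conj}) has remained open for non-isotrivial families of abelian varieties of dimension at least $2$. Our first main result settles it.

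\begin{theorem}\label{th-div}
Let $p:X\to S$ be a surjective morphism of projective manifolds whose general fibre is an abelian variety. Let $f:Y\to X$ be a Zariski dense holomorphic curve satisfying {\rm(\ref{slow})}. Then for every reduced effective divisor $D$ on $X$ and every $\eps>0$, we have
\[
T_f(r,D)\le N^{[1]}_f(r,D)+\eps T_f(r).
\]
\end{theorem}

Since $K_X$ is trivial on the generic fibre, (\ref{slow}) gives $T_f(r,K_X)=o(T_f(r))$. So this is (\ref{conj}), with no condition on the singularities of $D$ or on the degenerate fibres. When $S$ is a point, we recover the theorem of \cite{Y1}, which is not used in the proof. We make no claim about (\ref{conj}) when (\ref{slow}) fails.

Our second main result is the corresponding case of Vojta's conjecture on greatest common divisors.

\begin{theorem}\label{th-codim}
Let $p$ and $f$ be as in Theorem \ref{th-div}. Then for every closed subscheme $Z$ of $X$ of codimension at least $2$ and every $\eps>0$, we have
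\[
m_f(r,Z)+N_f(r,Z)\le\eps T_f(r).
\]
\end{theorem}

Condition (\ref{slow}) is automatic for a transcendental section of a family over an affine algebraic curve $Y$: we take $\rho$ algebraic, and the left-hand side is $O(\log r)$. In this setting we obtain the following.

\begin{corollary}\label{cor-sec}
Let $\mathcal A\to Y$ be an abelian scheme of positive relative dimension over a smooth affine curve, and let $f$ be a holomorphic section.

{\rm(a)} Every component of the geometric generic fibre of the Zariski closure of $f(Y)$ is a translate of an abelian subvariety.

{\rm(b)} If $f$ is Zariski dense, then it meets every reduced relatively ample divisor transversally at infinitely many points.
\end{corollary}

We also get a moving version of the theorem of Bloch, Ochiai and Kawamata which allows ramified covers. Its counterpart for algebraic sections is the geometric Bombieri--Lang conjecture for these varieties; see \cite{Xie} for the work of Xie--Yuan and Gao on it.

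\begin{corollary}\label{cor-gt}
Let $p:X\to S$ be a surjective morphism of projective manifolds. Assume that its general fibre is connected, of positive dimension, of general type and of maximal Albanese dimension. Then no Zariski dense curve $f:Y\to X$ satisfies {\rm(\ref{slow})}.
\end{corollary}

Let us describe the proofs. We regard $f$ as a point $P$ of an abelian variety $A$ over the differential field $k$ of all small functions, and we lift $P$ to Buium's jet spaces \cite{B1,B2}. The lift lies in a coset $E$ of a finite-dimensional vector extension of $A$, on which it solves a first-order differential equation. Using the Gauss map argument of Pillay--Ziegler \cite{PZ}, we show that every proper invariant subvariety of $E$ lies over a proper coset of $A$. It follows that the lift is Zariski dense in $E$ and that all proximity functions are negligible.

Next we construct an auxiliary section on $E$ which vanishes to high order, in the direction of the equation, along a given subvariety of codimension $2$. For a fixed abelian variety, such sections go back to \cite{Y1}. In a varying family, each differentiation raises the degree along the fibres of $E\to A$. The key point is that this degree contributes nothing to the height, so we may let it tend to infinity first. This gives Theorem \ref{th-codim}. As in \cite{Y1,NWY2,HV}, truncation $1$ is then reached by viewing tangencies as intersections of the lifted curve with a set of codimension $2$.

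Sections \ref{s-small} and \ref{s-jets} contain the preparatory results on small functions and on jets. Theorem \ref{th-codim} is proved in Section \ref{s-codim}. Theorem \ref{th-div} and the corollaries are proved in Section \ref{s-div}.

\section{Small functions}\label{s-small}

Fix a positive function $T=T(r)$ with $\log r=o(T)$. Fix an algebraic closure $\mathcal M$ of the field of meromorphic functions on $\C$. Each finite subextension is the field of meromorphic functions on a covering. The derivation $a\mapsto a'=da/dz$ extends to $\mathcal M$, with constants $\C$.

Each point $y$ of a covering $Y$ defines two \emph{places} $v$: an archimedean one, with $|a|_v:=|a(y)|$, and a finite one, with $|a|_v:=\exp(-\ord_ya)$. Let $\mu_r$ be the following measure on places. On archimedean places it is the pull-back of the Haar probability measure of $\{|z|=r\}$, divided by $\deg\rho$. It gives mass $w_r(\rho(y))/\deg\rho$ to the finite place at $y$. We ignore the null set of archimedean places where a nonzero function under consideration has a zero or a pole. For $a\ne0$, Jensen's formula and the definition of the characteristic read
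\begin{equation}\label{jensen}
\int\log|a|_v\,d\mu_r=O(1),\qquad T(r,a)=\int\log^+|a|_v\,d\mu_r .
\end{equation}
These integrals are unchanged when we pass to a larger covering.

A discrete set $\Sigma\subset\C$ is \emph{sparse} if $\sum_{z\in\Sigma}w_r(z)=o(T)$. A covering is \emph{tame} if it is unramified outside a sparse set. Let $\F\subset\mathcal M$ be the field of functions $a$ which live on some tame covering and satisfy $T(r,a)=O(T)$. Let $k\subset\F$ be the subfield of \emph{small} functions, those with $T(r,a)=o(T)$. The field $k$ is algebraically closed. Indeed, a root of a monic irreducible polynomial over $k$ has characteristic $o(T)$, and it can acquire new ramification only at the poles of the coefficients and the zeros of the discriminant. In each argument we work on a tame covering on which the finitely many functions involved are defined.

A set of places is \emph{thin} if it consists of all archimedean places and of the finite places above a sparse set. We always take it large enough to contain the ramified places. A function $\gamma$ of $v$ is \emph{negligible} if it vanishes outside a thin set and $\int|\gamma|\,d\mu_r=o(T)$. We write $\lesssim$ and $\approx$ for inequality and equality up to adding a negligible function. For instance, $\log^+|a|_v\approx0$ when $a\in k$.

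The lemma on logarithmic derivatives for algebroid functions \cite{Val} states that $m(r,a'/a)=O(\log^+T(r,a)+\log r)$. At a finite place, the pole order of $a'/a$ is at most the ramification index. Hence $\F$ and $k$ are differential fields, and for every thin set $\Theta$,
\begin{equation}\label{lld}
\mathbf 1_\Theta(v)\log^+|a^{(i)}/a|_v\approx0\qquad(a\in\F^*,\ i\ge1).
\end{equation}

Let $V$ be a projective variety over $k$, embedded by sections $\theta_0,\dots,\theta_N$ of a line bundle $L$, and let $P\in V(\F)$. Put $V_j:=\{\theta_j\neq0\}$. Let $j(v)$ be the first index for which $|\theta_j(P)|_v$ is maximal. If $Z$ is a closed subscheme not containing $P$, and its ideal on $V_j$ is generated by finitely many functions $\varphi_{ji}$, we set
\begin{equation}\label{weil}
\lambda_Z(v)=\lambda_Z(P,v):=\min_i\log^+\frac1{|\varphi_{j(v)i}(P)|_v},
\end{equation}
\[
h_Z(P):=\int\lambda_Z\,d\mu_r,\qquad N^{[1]}(Z):=\mu_r\{v\text{ finite}:\lambda_Z(v)>0\}.
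\]
We also put $h_L(P):=\int\log\max_j|\theta_j(P)|_v\,d\mu_r$, computed in any homogeneous coordinates of $P$.

The usual formalism of Weil functions and heights \cite{Lang,Sil} applies. Its error terms are bounded by finite sums of functions $\log^+|a|_v$ with $a\in k$, plus a constant at archimedean places, so they are negligible. Thus, up to negligible functions, $\lambda_Z$ is independent of the choices, increases with $Z$, and is compatible with pull-back. It turns products of ideals into sums and sums of ideals into minima. Up to $o(T)$, heights are additive and functorial in the line bundle, and $h_D=h_{\OO(D)}$ for an effective Cartier divisor $D$. Changing the choices or the tame covering changes $N^{[1]}(Z)$ by $o(T)$.

We need a form of Steinmetz's theorem \cite{St} on a thin set of places. The proof is his Wronskian argument.

\begin{lemma}\label{le-st}
Let $x\in\F\setminus k$, let $a_1,\dots,a_q\in k$, and let $\Theta$ be thin. Then
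\[
\int_\Theta\max_i\log^+\frac1{|x-a_i|_v}\,d\mu_r\le3\,T(r,x)+o(T).
\]
\end{lemma}

\begin{proof}
Let $M_s$ be the $\C$-span of the monomials of degree at most $s$ in the $a_i$. Its dimension grows polynomially in $s$. So we can choose $s$ with $\dim M_{s+1}\le2m$, where $m:=\dim M_s$. The space $M:=M_{s+1}\oplus xM_s$ has dimension at most $3m$. Let $\Delta\neq0$ be the Wronskian of a basis of $M$. A change of basis multiplies $\Delta$ by a nonzero constant.

For each $i$ we have $M=M_{s+1}\oplus(x-a_i)M_s$. Compute $\Delta$ in a basis adapted to this sum, and divide each column by its first entry. By (\ref{lld}), we get $\log|\Delta|_v\lesssim m\log|x-a_i|_v$ on $\Theta$. Hence
\[
\log|\Delta|_v\lesssim-m\max_i\log^+\frac1{|x-a_i|_v}+m\log^+|x|_v\quad\text{on }\Theta .
\]
We may enlarge $\Theta$ so that the $a_i$ have no pole outside it. At a place outside $\Theta$, let $t$ be the local coordinate $z-z_0$ and let $e\geq 0$ be the pole order of $x$. The functions in $t^eM$ are holomorphic, and their Wronskian is $t^{e\dim M}\Delta$. So $\log|\Delta|_v\le3m\log^+|x|_v$ there. We conclude by integrating and using (\ref{jensen}).
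\end{proof}

The next lemma combines this estimate with Siegel's division trick.

\begin{lemma}\label{le-roth}
Let $A$ be an abelian variety over $k$ and $Q\in A(\F)\setminus A(k)$. For every thin set $\Theta$ and every $\eps>0$, we have $\int_\Theta\lambda_{\{0\}}(Q,v)\,d\mu_r\le\eps T$.
\end{lemma}

\begin{proof}
Let $L$ be symmetric and very ample. Let $m\ge1$ and choose $Q_m\in A(\mathcal M)$ with $mQ_m=Q$. We first check that $Q_m\in A(\F)$. The variety $A$ comes from a projective abelian scheme over a finitely generated $\C$-subalgebra of $k$. Away from the poles of its generators, $Q$ is a holomorphic section of a smooth family of abelian varieties, on which multiplication by $m$ is unramified. So $Q_m$ lives on a tame covering. Its coordinates are algebraic over $\F$, hence have characteristic $O(T)$.

We have $h_L(Q_m)=m^{-2}h_L(Q)+o(T)$. Choose a section $\theta_0$ of $L$ vanishing neither at $Q_m$ nor at any point of $A[m]$. Since $Q_m\notin A(k)$, there is a section $\theta_1$ such that $x:=\theta_1/\theta_0$ satisfies $x(Q_m)\notin k$. The scheme $A[m]$ is a disjoint union of reduced points. Therefore
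\[
\lambda_{\{0\}}(Q,v)\approx\max_{a\in A[m]}\lambda_{\{a\}}(Q_m,v)\lesssim\max_{a\in A[m]}\log^+\frac1{|x(Q_m)-x(a)|_v}.
\]
By Lemma \ref{le-st}, the integral over $\Theta$ is at most $3m^{-2}h_L(Q)+o(T)$. Since $h_L(Q)=O(T)$, it suffices to take $m$ large.
\end{proof}

\section{Jets}\label{s-jets}

We recall Buium's jet spaces \cite{B1,B2}. For a variety $V$ over $k$, the scheme $J_sV$ represents the functor $R\mapsto V(R[t]/(t^{s+1}))$, where $k$ acts on $R[t]/(t^{s+1})$ by $a\mapsto\sum a^{(i)}t^i/i!$. The functor $J_s$ commutes with products and with open and closed immersions. If $V$ is affine with coordinates $x_l$, then $J_sV$ is affine with coordinates $x_l^{(i)}$, $0\le i\le s$. The limit $J_\infty V$ carries a functorial derivation $\delta$, which extends that of $k$ and sends $x_l^{(i)}$ to $x_l^{(i+1)}$. A point $P\in V(\F)$ has a lift $\widehat P\in J_\infty V(\F)$ satisfying
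\begin{equation}\label{hor}
(\delta\varphi)(\widehat P)=\varphi(\widehat P)'
\end{equation}
for all local functions $\varphi$. We also write $\widehat P$ for its images in the $J_sV$. If $V$ is defined over $\C$, then $J_sV$ is the base change of the ordinary jet space.

A closed subscheme is \emph{invariant} if its ideal is stable under $\delta$. In characteristic zero, the reduced irreducible components of an invariant Noetherian subscheme are invariant.

Let $A$ be an abelian variety over $k$ of dimension $n\ge1$, embedded by nonzero sections $\theta_j$ of $L$, with charts $A_j$. The $J_sA$ are commutative algebraic groups, and $J_sA\to A$ is surjective with a vector group as kernel. By a \emph{coset} we mean a translate of a closed subgroup by a $k$-point. We fix a point $P\in A(\F)$ which is \emph{non-degenerate}, meaning that it lies in no coset other than $A$.

\begin{lemma}\label{le-bd}
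For every $\varphi\in\OO(J_sA_j)$, the function $\mathbf 1_{\{j(v)=j\}}\log^+|\varphi(\widehat P)|_v$ is negligible. In particular, a global regular function on a closed subvariety of $J_sA$ containing $\widehat P$ takes its value at $\widehat P$ in $k$.
\end{lemma}

\begin{proof}
It suffices to treat $\varphi=x^{(i)}$ with $x=\theta_l/\theta_j$ and $x(P)\ne0$. If $j(v)=j$, then $|x(P)|_v\le1$. At an unramified finite place, this gives $|x(P)^{(i)}|_v\le1$. At the other places we use $|x(P)^{(i)}|_v\le|x(P)^{(i)}/x(P)|_v$ and (\ref{lld}). For the second assertion, extend the function to each affine variety $J_sA_j$ and sum over $j$.
\end{proof}

\begin{proposition}\label{pr-E}
There are a connected algebraic group $G\subset J_\infty A$ and a coset $E$ of $G$ containing $\widehat P$ with the following properties.

{\rm(i)} The projection $\pi:G\to A$ is surjective, its kernel $U$ is a vector group of dimension $u\le n$, and no proper closed subgroup of $G$ surjects onto $A$.

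{\rm(ii)} For large $s$, $E$ maps isomorphically onto the smallest coset of $J_sA$ containing $\widehat P$.

{\rm(iii)} $G$ and $E$ are invariant.
\end{proposition}

\begin{proof}
Let $E_s$ be the smallest coset of $J_sA$ containing $\widehat P$, and $G_s$ its group. By minimality, $G_s$ is connected and $E_{s+1}$ maps onto $E_s$. Also $G_0=A$. Let $U_s$ be the kernel of $G_s\to A$, which is a vector group.

There is no nonzero homomorphism $G_s\to\mathbb G_a$. Otherwise we would get a nonconstant regular function on $E_s$ whose fibres are cosets. By Lemma \ref{le-bd}, $\widehat P$ would lie in a fibre over a $k$-point, contrary to minimality. It follows that the map $U_s^\vee\to\operatorname{Ext}(A,\mathbb G_a)=H^1(A,\OO_A)$ which classifies the extension is injective, so $\dim U_s\le n$. It also follows that a closed subgroup surjecting onto $A$ equals $G_s$, because the quotient by it is a vector group.

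The kernel of $G_{s+1}\to G_s$ is a vector group and the dimensions are bounded. So this map is an isomorphism for large $s$. Taking the limits $G$ and $E$, we obtain (i) and (ii).

Let $V\subset E$ be the Zariski closure of $\widehat P$ over $k$. It is invariant by (\ref{hor}). For large $m$, the group $G$ is the closure of the image of $V^{2m}$ under $(x_i,y_i)\mapsto\sum(x_i-y_i)$. Likewise $E$ is the closure of the image of $V\times G$ under addition. These maps commute with $\delta$, which gives (iii).
\end{proof}

We also write $\pi$ for the projection $E\to A$. We now come to the main result of this section. The first step of its proof adapts the argument of \cite{PZ}.

\begin{proposition}\label{pr-inv}
Let $W\subsetneq E$ be an irreducible invariant subvariety. Then $\pi(W)$ is contained in a proper coset of $A$. Consequently, $\widehat P$ is Zariski dense in $E$ and $P$ is Zariski dense in $A$ over $k$.
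\end{proposition}

\begin{proof}
The last assertion follows by applying the first to the closure of $\widehat P$. Suppose that $\pi(W)$ lies in no proper coset. Let $H\subsetneq G$ be the stabilizer of $W$. Put $A':=A/\pi(H)$ and let $q:E\to A'$ be the projection. By Proposition \ref{pr-E}(i), $A'\neq0$.

\medskip\noindent\emph{Step 1: $A'$ is defined over $\C$.}
Let $\mathfrak m$ be the maximal ideal of $\OO_{G,0}$. It is stable under $\delta$. So $M:=\OO_{G,0}/\mathfrak m^{e+1}$ is a finite-dimensional differential module over $k$. For a smooth point $x$ of $W$, let $\gamma_e(x)\subset M$ be the image of the ideal of $W-x$. This defines a morphism $\gamma_e$ from the smooth locus of $W$ to a Grassmannian.

If $\gamma_e(x)=\gamma_e(y)$ for all $e$, then the irreducible varieties $W-x$ and $W-y$ have the same formal germ at $0$, so $x-y\in H$. The closed sets $\{\gamma_e(x)=\gamma_e(y)\}$ decrease with $e$. Hence for $e$ large, $q$ is constant on the fibres of $\gamma_e$, and $q|_W$ factors rationally through $\gamma_e$.

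Addition $G\times W\to E$ commutes with $\delta$, and $W$ is invariant. Therefore the value of $\gamma_e$ at the generic point is a $\delta$-stable subspace of $M\otimes_kk(W)$. Let $\Omega$ be the algebraic closure of a Picard--Vessiot extension of $k$ for $M$. Its field of constants is $\C$, and $M\otimes\Omega$ has a basis killed by $\delta$. In this basis, the reduced echelon matrix of a $\delta$-stable subspace of $M\otimes\Omega(W)$ has entries $c_i$ with $\delta c_i=0$. Indeed, the derivative of each row lies in the subspace and vanishes in all pivot columns.

The constants of $\Omega(W)$ are linearly disjoint from $\Omega$ over $\C$. So the function field $\Omega(c_i)$ of the image of $\gamma_e$ is that of $\Gamma\times_\C\Omega$, where $\Gamma$ is a smooth projective complex model of $\C(c_i)$. We thus get a rational map from $\Gamma_\Omega$ to $A'_\Omega$ whose image lies in no proper coset. Hence $A'_\Omega$ is a quotient of $\operatorname{Alb}(\Gamma)_\Omega$. Closed subgroups and homomorphisms of abelian varieties do not change under extensions of algebraically closed fields of characteristic zero. It follows that $A'=A_0\times_\C k$ for a complex abelian variety $A_0$.

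\medskip\noindent\emph{Step 2: $H$ contains $U$.}
Choose an abelian subvariety $C\subset A$ which maps isogenously onto $A'$. It is also defined over $\C$, so constant jets give a homomorphic section $\sigma:C\to J_sC\subset J_sA$. Take $s$ large. The quotient $J_sA/G$ is a vector group and $C$ is complete, so $\sigma(C)\subset G$. The subgroup $H+\sigma(C)$ surjects onto $A$, hence equals $G$. Thus $G/H$ is complete, and the image of $U$ in it is trivial. Therefore $W=q^{-1}(W')$ for a subvariety $W'\subset A'$ with trivial stabilizer.

\medskip\noindent\emph{Step 3: the image $Q$ of $P$ in $A'$ is a $k$-point.}
We have $J_1A'=A'\times\operatorname{Lie}A'$. Write $\widehat Q=(Q,\nu)$. By Lemma \ref{le-bd}, $\nu$ is defined over $k$. By minimality, $E$ maps into $A'\times\{\nu\}$. Let $\delta_0$ be the derivation of $A_0\times_\C k$ acting only on $k$, and view $\nu$ as a translation-invariant vector field. For a local function $\varphi$ on $A'$, we then have $\delta(\varphi\circ q)=(\delta_0\varphi+\nu\varphi)\circ q$ on $E$. So the ideal of $W'$ is stable under $\delta_0+\nu$.

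Over $\F$, the chain rule gives
\[
\delta_0\big(\varphi(\cdot+Q)\big)=(\delta_0\varphi+\nu\varphi)(\cdot+Q).
\]
Thus the ideal of $W'-Q$ is stable under $\delta_0$. Such an ideal is generated by elements defined over the constants. So $W'=W_0+Q$ for a complex subvariety $W_0$ of $A_0$. The closed set $\{a\in A':W_0+a\subset W'\}$ is defined over $k$. Since $W'$ has trivial stabilizer, $Q$ is its only geometric point. Hence $Q\in A'(k)$. As $A'\ne0$, this contradicts the non-degeneracy of $P$.
\end{proof}

\section{Proof of Theorem \ref{th-codim}}\label{s-codim}

We keep the notation of Section \ref{s-jets} and put $E^j:=\pi^{-1}(A_j)$, an affine variety. For a proper closed subscheme $Z$ of $E$, define $\lambda_Z$ and $N^{[1]}(Z)$ as in (\ref{weil}), using $\widehat P$ and the charts $E^j$. Lemma \ref{le-bd} shows that, up to negligible functions, $\lambda_Z$ is independent of the generators, increases with $Z$, and is additive for products of ideals. For $Z\subset A$, we have $\lambda_{\pi^{-1}Z}\approx\lambda_Z$.

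\begin{proposition}\label{pr-prox}
Let $Z$ be a proper closed subscheme of $A$.

{\rm(i)} For every thin set $\Theta$ and every $\eps>0$, we have $\int_\Theta\lambda_Z\,d\mu_r\le\eps T$.

{\rm(ii)} The function $\lambda_Z$ is bounded outside some thin set.
\end{proposition}

\begin{proof}
(i) Let $I$ be the ideal of $\pi^{-1}Z$. The increasing sequence of ideals generated by $I,\delta I,\dots,\delta^mI$ stabilizes, and its limit defines a proper invariant subscheme $Z'$ of $E$. By (\ref{lld}) and (\ref{hor}), $\lambda_Z\lesssim\lambda_{Z'}$ on $\Theta$. By Proposition \ref{pr-inv}, the components of $Z'$ lie over proper cosets $b_i+B_i$ of $A$. The Nullstellensatz then gives a constant $c$ such that
\[
\lambda_{Z'}\lesssim c\sum_i\lambda_{b_i+B_i}\approx c\sum_i\lambda_{\{0\}}(Q_i,\cdot),
\]
where $Q_i$ is the image of $P-b_i$ in $A/B_i$. Since $P$ is non-degenerate, $Q_i$ is not a $k$-point. So Lemma \ref{le-roth} applies.

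(ii) Let $\varphi\neq0$ be one of the generators of the ideal of $Z$ on $A_j$. Since $\OO(E^j)$ is Noetherian, there is a relation $\delta^{m+1}\varphi=\sum_{i\le m}g_i\,\delta^i\varphi$ with $g_i\in\OO(E^j)$. Outside a thin set, the $g_i(\widehat P)$ are holomorphic at every place with $j(v)=j$, by Lemma \ref{le-bd}. Near such a place, the nonzero function $\varphi(P)$ solves a monic linear differential equation of order $m+1$ with holomorphic coefficients. So it vanishes to order at most $m$.
\end{proof}

We now construct the auxiliary section. Over each $A_j$, the $U$-torsor $E$ is trivial, with fibre coordinates $\xi_1,\dots,\xi_u$, and the transition maps are translations. Let $\mathcal E_d\subset\pi_*\OO_E$ be the sheaf of functions of degree at most $d$ in $\xi$. Then
\begin{equation}\label{graded}
\bigoplus_d\mathcal E_d/\mathcal E_{d-1}=\OO_A[\xi_1,\dots,\xi_u].
\end{equation}
Each $\OO(E^j)$ is finitely generated over $k$. So there is an integer $c$ with $\delta\,\mathcal E_d(A_j)\subset\mathcal E_{d+c}(A_j)$ for all $d$ and $j$. For a section $s$ of $L^m\otimes\mathcal E_d$, put $s_j:=s/\theta_j^m\in\OO(E^j)$.

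\begin{lemma}\label{le-aux}
Let $Z\subset E$ be an irreducible subvariety of codimension at least $2$, and let $\eta>0$. There are positive integers $m,d,\ell$ with $m\le\eta\ell$, and a nonzero section $s\in H^0(A,L^m\otimes\mathcal E_d)$, such that $\delta^is_j$ vanishes on $Z\cap E^j$ for all $j$ and all $0\le i<\ell$.
\end{lemma}

\begin{proof}
Since $H^1(A,L^m)=0$, formula (\ref{graded}) gives
\begin{equation}\label{lower}
h^0(L^m\otimes\mathcal E_d)=h^0(L^m)\binom{d+u}{u}\ge m^n\binom{d+u}u .
\end{equation}
Let $\mathcal F_d$ be the image of $\mathcal E_d$ in $\pi_*\OO_Z$. We claim that there is $C>0$ such that, for every fixed large $m$,
\begin{equation}\label{upper}
h^0(L^m\otimes\mathcal F_d)\le\big(Cm^{n-2}+o(1)\big)\binom{d+u}u\qquad(d\to\infty).
\end{equation}
If $u=0$, this is clear because $\dim Z\le n-2$. Let $u\ge1$. The graded algebra $\bigoplus\mathcal F_d/\mathcal F_{d-1}$ is a quotient of (\ref{graded}). It is also the quotient of the Rees algebra $\bigoplus\mathcal F_dt^d$ by $t$, so it has dimension at most $\dim Z$. It therefore defines a subscheme $Z_\infty\subset A\times\PP^{u-1}$ of dimension at most $n+u-3$.

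For $d$ large, $\mathcal F_d/\mathcal F_{d-1}$ is the direct image of $\OO_{Z_\infty}(d)$. By Fujita's vanishing theorem \cite[Th. 1.4.35]{Laz}, the twists by $L^m\boxtimes\OO(d)$ of the structure sheaf and of the ideal of $Z_\infty$ have no higher cohomology when $m,d\ge m_0$. Increasing $m_0$, we get for such $m,d$
\[
h^0(L^m\otimes\mathcal F_d/\mathcal F_{d-1})=\chi(m,d)\le h^0(L^m)\binom{d+u-1}{u-1},
\]
where $\chi$ is the Hilbert polynomial of $Z_\infty$. Its total degree is at most $n+u-3$. The inequality shows that its degree in $d$ is at most $u-1$. So the coefficient of $d^{u-1}$ is $O(m^{n-2})$. Summing over the graded pieces gives (\ref{upper}).

Let $V_i$ be the set of sections $s$ of $L^m\otimes\mathcal E_d$ such that $s_j,\dots,\delta^{i-1}s_j$ vanish on $Z\cap E^j$ for all $j$. By the Leibniz rule, $V_i$ is a $k$-vector space. For $s\in V_i$, the same rule shows that the restrictions $\delta^is_j|_Z$ depend $k$-linearly on $s$ and have the transition functions of $L^m$. So they define a $k$-linear map
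\[
V_i\longrightarrow H^0(A,L^m\otimes\mathcal F_{d+ic})
\]
with kernel $V_{i+1}$. Hence $V_\ell$ has codimension at most $\ell\,h^0(L^m\otimes\mathcal F_{d+\ell c})$ in $V_0$.

Take $\ell:=\lfloor m^2/(2C)\rfloor$, with $m$ so large that (\ref{upper}) holds and $m\le\eta\ell$. Now let $d\to\infty$. By (\ref{upper}), the codimension is at most $(m^n/2+o(1))\binom{d+u}u$. By (\ref{lower}), $V_\ell\neq0$ for large $d$.
\end{proof}

\begin{proposition}\label{pr-count}
Let $Z\subsetneq E$ be an irreducible subvariety which is invariant or has codimension at least $2$. Then $N^{[1]}(Z)\le\eps T$ for every $\eps>0$.
\end{proposition}

\begin{proof}
Suppose first that $Z$ is invariant. The generators $\varphi_i$ of its ideal on $E^j$ satisfy $\delta\varphi_i=\sum_lg_{il}\varphi_l$ with $g_{il}\in\OO(E^j)$. Outside a thin set, near a place with $j(v)=j$, the vector $(\varphi_i(\widehat P))_i$ thus solves a linear system with holomorphic coefficients. It is not identically zero, so it does not vanish at that place. Hence $N^{[1]}(Z)=o(T)$.

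Suppose now that $Z$ has codimension at least $2$. Take $s$ as in Lemma \ref{le-aux}. By Proposition \ref{pr-inv}, the functions $s_j(\widehat P)$ are nonzero. Put
\[
\psi(v):=-\log|s_{j(v)}(\widehat P)|_v=m\log\max_j\big|(\theta_j/\theta_0)(P)\big|_v-\log|s_0(\widehat P)|_v .
\]
By (\ref{jensen}), we have $\int\psi\,d\mu_r=m\,h_L(P)+O(1)$. By Lemma \ref{le-bd}, the negative part of $\psi$ is negligible, whatever the size of $d$.

Outside a thin set, the condition $\lambda_Z(v)>0$ forces each $(\delta^is_{j(v)})(\widehat P)$ with $i<\ell$ to vanish at $v$. By (\ref{hor}), this means that $\psi(v)\ge\ell$. Therefore
\[
\ell\,N^{[1]}(Z)\le m\,h_L(P)+o(T).
\]
Since $m\le\eta\ell$ and $h_L(P)=O(T)$, it suffices to take $\eta$ small.
\end{proof}

\begin{corollary}\label{cor-gcd}
If $Z\subset A$ is a closed subscheme of codimension at least $2$, then $h_Z(P)\le\eps T$ for every $\eps>0$.
\end{corollary}

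\begin{proof}
By Proposition \ref{pr-prox}(ii), there are a thin set $\Theta$ and a constant $c$ such that
\[
h_Z(P)\le\int_\Theta\lambda_Z\,d\mu_r+c\,N^{[1]}(Z).
\]
Apply Proposition \ref{pr-prox}(i) to the first term, and Proposition \ref{pr-count} to the components of $\pi^{-1}Z$.
\end{proof}

It remains to pass from the curve $f$ to a non-degenerate point.

\begin{lemma}\label{le-red}
Let $p,f$ be as in Theorem \ref{th-div}, and take $T:=T_f$. There is an abelian variety $A\subset X\times_\C k$ of positive dimension such that $f$ defines a non-degenerate point $P\in A(\F)$. Moreover, a reduced divisor of $X$ restricts to a reduced, possibly empty, divisor of $A$. A subscheme of $X$ of codimension at least $2$ restricts to one of codimension at least $2$.
\end{lemma}

\begin{proof}
By (\ref{slow}), $Y$ is tame. Pull-back by $f$ embeds $\C(X)$ in $\F$ and $\C(S)$ in $k$. Let $K$ be the algebraic closure of $\C(S)$ in $k$, and let $V$ be the fibre of $p$ over $K$. After choosing an origin, $V$ is an abelian variety. The curve $f$ defines a point $P\in V(\F)$ which is generic over $K$.

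Let $A=b+B$ be the smallest coset of $V_k$ containing $P$, with origin $b$. Then $B$ is connected and $P$ is non-degenerate in $A$. We have $B\ne0$ because $P$ has height $T+O(1)$. The abelian subvariety $B$ is defined over $K$, and the image of $b$ in $V/B$ equals that of $P$, so it is generic over $K$. Thus $A$ is a geometric generic fibre of $V\to V/B$. Passing to a geometric generic fibre does not lower codimension, and in characteristic zero it preserves reducedness. We apply this to $X\to S$ and then to $V\to V/B$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th-codim}]
Take $A,P$ as in Lemma \ref{le-red}, with the embedding induced by $X\subset\PP^N$. Homogeneous equations of $Z$ also define $Z\cap A$. With these equations,
\[
m_f(r,Z)+N_f(r,Z)=h_{Z\cap A}(P)+O(1).
\]
The theorem follows from Corollary \ref{cor-gcd}.
\end{proof}

\section{Proof of Theorem \ref{th-div}}\label{s-div}

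\begin{proposition}\label{pr-smt}
Let $P\in A(\F)$ be non-degenerate and let $D$ be a reduced effective divisor on $A$. Then $h_D(P)\le N^{[1]}(D)+\eps T$ for every $\eps>0$.
\end{proposition}

\begin{proof}
Let $I$ be the ideal of $\pi^*D$. This divisor is reduced because $\pi$ is smooth. Let $W_1,\dots,W_q$ be the components of the zero set of $I+\delta I$. If $W_i$ has codimension $1$, then $I$ agrees with the ideal of $W_i$ at the generic point of $W_i$. That prime ideal is then stable under $\delta$ at the generic point, hence everywhere. So each $W_i$ is invariant or has codimension at least $2$.

Outside a thin set, if $\lambda_D(v)\ge2$, then $\varphi(P)$ and $\varphi(P)'$ vanish at $v$ for each generator $\varphi$ of $I$ on the chart $j(v)$. After enlarging the thin set, it follows that $\lambda_{W_i}(v)>0$ for some $i$. Together with Proposition \ref{pr-prox}(ii), this gives a thin set $\Theta$ and a constant $c$ such that
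\[
h_D(P)\le N^{[1]}(D)+\int_\Theta\lambda_D\,d\mu_r+c\sum_iN^{[1]}(W_i).
\]
We conclude by Propositions \ref{pr-prox}(i) and \ref{pr-count}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th-div}]
Take $A,P$ as in Lemma \ref{le-red}. By the First Main Theorem, $T_f(r,D)=h_{D\cap A}(P)+o(T)$. We also have $N_f^{[1]}(r,D)=N^{[1]}(D\cap A)+o(T)$. Since $D\cap A$ is reduced, Proposition \ref{pr-smt} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-sec}]
(a) Let $K\subset\mathcal M$ be the algebraic closure of $\C(z)$, and let $A$ be the geometric generic fibre of $\mathcal A$, an abelian variety over $K$. Let $V\subset A$ be the closure over $K$ of the point $P$ defined by $f$. The components in question are the conjugates of $V$. Dividing $A$ by the stabilizer of $V$, we may assume that this stabilizer is trivial. We must show that $V$ is a point.

Otherwise some coordinate of $P$ is transcendental over $\C(z)$, so the height $T$ of $P$ satisfies $\log r=o(T)$. For this $T$, we have $K\subset k$ and $P\in A(\F)\setminus A(k)$. Let $b+B$ be the smallest coset of $A_k$ containing $P$. Then $B$ is nonzero and defined over $K$. By Proposition \ref{pr-inv}, $P$ is dense in $b+B$, so $b+B\subset V_k$. Hence $P+\beta\in V$ for every $\beta\in B(K)$. As $P$ is generic in $V$ over $K$, the group $B$ stabilizes $V$. This is a contradiction.

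(b) Apply Theorem \ref{th-div} to a smooth projective compactification of $\mathcal A$ and to the closure $D$ of the divisor. The counting function of the points where $\ord f^*D=1$ is at least
\[
2N^{[1]}_f(r,D)-N_f(r,D)\ge T_f(r,D)-2\eps T_f(r)-O(1).
\]
By relative ampleness, $T_f(r,D)\ge c\,T_f(r)-O(\log r)$ for some $c>0$. Since $\log r=o(T_f(r))$, there are infinitely many such points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-gt}]
Suppose that $f$ is such a curve and take $T:=T_f$. As in Lemma \ref{le-red}, it defines a point $P$ of the geometric generic fibre $V$, generic over $K\subset k$. Let $\alpha:V\to A$ be the Albanese map, which is generically finite onto its image. Let $b+B$ be the smallest coset of $A_k$ containing $\alpha(P)$. We have $B\ne0$, since $P$ is algebraic over $K(\alpha(P))$ and is not a $k$-point.

The fibre of $V_k\to(A/B)_k$ through $P$ is a geometric generic fibre of the map from $V$ onto its image. So its component $F$ containing $P$ is smooth, of general type, and generically finite over its image in $b+B$. By Proposition \ref{pr-inv}, $\alpha(P)$ is dense in $b+B$. Hence $\alpha:F\to b+B$ is surjective and $P$ is dense in $F$.

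The ramification divisor of this map represents $K_F$. Let $R$ be one of its prime components. If $\alpha(R)$ has codimension at least $2$, then $h_R(P)\le\eps T$ by Corollary \ref{cor-gcd}. Otherwise $D:=\alpha(R)$ is a divisor with $\alpha^*D\ge2R$. Then $\lambda_R\lesssim\lambda_D$ everywhere, and $\lambda_R\le\lambda_D-\min\{1,\lambda_D\}$ outside a thin set. Proposition \ref{pr-smt} again gives $h_R(P)\le\eps T$.

Thus $h_{K_F}(P)\le\eps T$ for every $\eps>0$. On the other hand, $K_F$ is big and $P$ is dense in $F$, so $T\le c\,h_{K_F}(P)+o(T)$ for some constant $c>0$. This is a contradiction.
\end{proof}

\end{document}
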